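# The vertex index of the Euclidean ball

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the 2007 conjecture of Bezdek and Litvak: if the convex hull of $p_1,\dots,p_N\in\mathbb R^d$ contains the unit ball, then $\sum|p_i|\ge 2d^{3/2}$. Equality holds only for the regular cross-polytope. The proof constructs a random test point in the polar polytope, whose covariance solves a fixed-point equation. The same test point gives sharp bounds for coverings of the sphere by few caps and for Gaussian polarization by $2d$ points.

## 1. Introduction

Let $d\ge2$, and let $B^d$ be the Euclidean unit ball. The *vertex index* of an origin-symmetric convex body $K\subset\mathbb R^d$ is
$$\operatorname{vein}(K)=\inf\Big\{\sum_i\|p_i\|_K:\ K\subset\operatorname{conv}\{p_i\}\Big\},$$
where the number of points is not restricted. Bezdek and Litvak [BL] introduced it in connection with the illumination problem. For smooth bodies it equals Bezdek's illumination parameter. The points $\pm\sqrt d\,e_j$ show that $\operatorname{vein}(B^d)\le 2d^{3/2}$, and [BL, Conjecture B] asserts equality.

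### Previous results

Bezdek and Litvak proved the conjecture for $d=2,3$, and the lower bound $d^{3/2}/\sqrt{2\pi e}$ in general. Gluskin and Litvak [GL] improved this to $d^{3/2}/\sqrt3$.

For a fixed number $N=d+k$ of points of equal norm, the problem is to cover the sphere $S^{d-1}$ by $N$ equal caps of least radius $\varphi$. For $k\le d$, Böröczky and Wintsche [BW] conjectured that $k$ mutually orthogonal regular simplices of nearly equal dimensions are optimal. This is known for $k\le2$ [BW]. Tikhomirov [T] proved $\cos\varphi\le c\sqrt k/d$ with an absolute constant $c$.

Very recently, Ivanov [I] treated the case of $2d$ points of equal norm (Zong's problem), and we claim no novelty for that case. For $2d$ points of arbitrary norms he conjectures $\sum|p_i|^2\ge2d^2$ [I, Conjecture 4.1]. He also lists the stronger Bezdek–Litvak statement as a conjecture [I, Conjecture 4.3].

### New results

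**Theorem 1.** *If $B^d\subset\operatorname{conv}\{p_1,\dots,p_N\}$, then $\sum_i|p_i|\ge2d^{3/2}$. Equality holds exactly when the nonzero $p_i$ are the $2d$ vectors $\pm\sqrt d\,e_j$ for some orthonormal basis $(e_j)$. In particular,*
$$\operatorname{vein}(B^d)=2d^{3/2}\qquad\text{for every }d.$$

This is the case $m=1$ of the following family of inequalities.

**Theorem 2.** *If $B^d\subset\operatorname{conv}\{p_1,\dots,p_N\}$, then for every real $m>0$,*
$$\sum_i|p_i|^{2/(m+1)}\ \ge\ d\Big(1+\frac1m\Big)(md)^{1/(m+1)}.\tag{1}$$
*Equality holds if and only if $m$ is an integer dividing $d$ and the nonzero $p_i$ are the vertices of $d/m$ regular $m$-simplices, centred at $0$, of circumradius $\sqrt{md}$, lying in mutually orthogonal subspaces.*

**Corollary 3.**

1. *If $B^d\subset\operatorname{conv}\{p_1,\dots,p_N\}$, then $\sum|p_i|^2\ge Nd^2/(N-d)$. For $N=2d$ this is Ivanov's Conjecture 4.1.*
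2. *If $d+k$ closed caps of radius $\varphi<\pi/2$ cover $S^{d-1}$, then $\cos\varphi\le\sqrt k/d$. Equality is possible exactly when $k\mid d$ and the centres form $k$ mutually orthogonal regular $(d/k)$-simplices centred at $0$. Thus the Böröczky–Wintsche conjecture holds whenever $k\mid d$.*
3. *For $1\le r\le2$, the unit ball of $\ell_r^d$ has vertex index $2d^{2-1/r}$.*

Our last result concerns polarization. For broad classes of potentials, the cross-polytope is known to maximize the minimum of the potential within restricted families of $2d$-point configurations. These include antipodal configurations [B], configurations lying in a slab $|\langle\cdot,z\rangle|\le d^{-1/2}$ with $|z|=1$, and, given its covering optimality, spherical 2-designs [BDHSS]. For steep Gaussians we remove all restrictions.

**Theorem 4.** *Let $u_1,\dots,u_{2d}\in S^{d-1}$ and $\alpha>0$. Suppose that either* (a) $\sum u_i=0$, *or* (b) $\alpha\ge3\sqrt d$. *Then*
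$$\min_{z\in S^{d-1}}\sum_{i=1}^{2d}e^{-\alpha|z-u_i|^2}\le 2d\,e^{-2\alpha}\cosh\frac{2\alpha}{\sqrt d}.$$
*The regular cross-polytope attains equality.*

We do not settle the covering conjecture when $k\nmid d$, or the polarization problem when both (a) and (b) fail.

### The method

Our method has a loose parallel in the work of Bétermin, Faulhuber and Steinerberger [BFS] on Gaussian lattice sums, which motivates Theorem 4. They do not track the true minimizer. They evaluate at a substitute point, which satisfies convenient algebraic relations, is independent of the potential, and becomes a deep hole at the conjectured optimum. Our substitute point is random, and the algebraic relation is imposed on its covariance.

**Theorem 5 (the test point).** *Suppose $P=\{x\in\mathbb R^d:\langle p_i,x\rangle\le1,\ 1\le i\le N\}$ is bounded. Then there are a positive definite matrix $C$ satisfying*
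$$C^{-1}=\sum_{i=1}^N\frac{p_ip_i^{T}}{1+\langle p_i,Cp_i\rangle}\tag{2}$$
*and a finitely supported random vector $X\in P$ with $\mathbb EX=0$ and $\mathbb E\,XX^T=C$.*

For the cross-polytope $\{\pm e_j\}$, equation (2) forces $C=I$. Since $P=[-1,1]^d$, this forces $X\in\{\pm1\}^d$, so $X$ always points to a deep hole. For any given configuration, the same $X$ serves for every $m$ in Theorem 2 and every $\alpha$ in Theorem 4.

Equations of the form (2) appear in statistics as M-estimators of scatter [M]. For symmetric polytopes, a related lower bound on the maxima of quadratic forms is due to Ball and Prodromou [BP]. We use no results from these papers.

## 2. Construction of the test point

We write $\preceq$ for the semidefinite order. Since $P$ is bounded, the $p_i$ span $\mathbb R^d$. For $x\in P$ and a symmetric matrix $C\succeq0$, put
$$y_i=1-\langle p_i,x\rangle\ge0,\qquad s_i=\langle p_i,Cp_i\rangle .$$
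Note that $s_i=0$ if and only if $Cp_i=0$. Call the pair $(x,C)$ *admissible* if
$$\sum_{i:\,s_i>0}\frac{\langle p_i,Cw\rangle^2}{y_i^2+s_i}\le\langle w,Cw\rangle\qquad\text{for all }w\in\mathbb R^d.\tag{3}$$

**Lemma 6.** *The set of admissible pairs is compact. For an admissible pair, $s_j>0$ implies $y_j>0$.*

*Proof.* First regard (3) as a condition on an arbitrary pair $(y,C)$ with $y\in\mathbb R^N$ and $C\succeq0$. It is invariant under $(y,C)\mapsto(\tau y,\tau^2C)$ for $\tau>0$. It is also a closed condition: along a convergent sequence, the terms whose limiting $s_i$ is positive converge, and the other terms are nonnegative.

Suppose that (3) holds with $y_j=0$ and $s_j>0$. Take $w=p_j$. The $j$th term alone equals the right side, so $\langle p_i,Cp_j\rangle=0$ for all $i\neq j$. Then $P$ contains the ray through $-Cp_j\ne0$, which is impossible. Hence $y_j=0$ implies $Cp_j=0$.

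It remains to prove boundedness. Suppose $(x_n,C_n)$ are admissible and $\operatorname{tr}C_n\to\infty$. Rescale with $\tau^2=1/\operatorname{tr}C_n$ and pass to a convergent subsequence. The limit satisfies (3) with $y=0$ and $\operatorname{tr}C=1$. But then $Cp_j=0$ for all $j$, so $C=0$, a contradiction. ∎

The next proposition is the main step.

**Proposition 7.** *Let $q(x)=\langle x,Kx\rangle+\langle b,x\rangle$, where $K$ is any symmetric matrix and $b\in\mathbb R^d$. Every admissible pair satisfies*
$$q(x)+\operatorname{tr}(KC)\le\max_Pq.$$

*Proof.* Fix $\varepsilon>0$, and let $(x,C)$ maximize
$$J(x,C)=q(x)+\operatorname{tr}(KC)+\varepsilon|x|^2$$
over the admissible pairs. We show that $\operatorname{tr}(KC)\le0$ at this maximizer. It follows that $\max J\le\max_Pq+\varepsilon\max_P|x|^2$, and letting $\varepsilon\to0$ proves the proposition.

Assume instead that $\operatorname{tr}(KC)>0$. We construct a curve of admissible pairs through $(x,C)$ along which $J$ has positive second derivative.

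*Step 1: normalization.* Write $C=FF^T$, where $F$ is a $d\times r$ matrix of rank $r\ge1$. Sums in this proof run over the indices with $s_i>0$. For these indices put
$$v_i=\frac{F^Tp_i}{\sqrt{y_i^2+s_i}}\in\mathbb R^r,\qquad \zeta_i=\frac{y_i}{\sqrt{y_i^2+s_i}}.$$
Then $|v_i|^2+\zeta_i^2=1$, and $\zeta_i>0$ by Lemma 6. Condition (3) says that
$$R:=I-\sum v_iv_i^T\succeq0.$$

*Step 2: choice of direction.* On symmetric $r\times r$ matrices, define
$$\mathcal T(Z)=\sum\langle v_i,Zv_i\rangle\,v_iv_i^T.$$
This map preserves $\preceq$ and is self-adjoint for the trace inner product. Moreover,
$$\mathcal T(I)\preceq(\max_i|v_i|^2)\,I\prec I.$$
Hence $\mathcal T$ is a strict contraction in operator norm, and $\mathrm{Id}-\mathcal T$ is invertible. Let $H$ solve
$$H-\mathcal T(H)=F^TKF.$$
Taking traces gives $\operatorname{tr}\big(H(I-\mathcal T(I))\big)=\operatorname{tr}(KC)>0$. So the largest eigenvalue $\nu$ of $H$ is positive. Let $e$ be a corresponding unit eigenvector.

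*Step 3: the curve.* Consider the equation
$$\Gamma^{-1}=R+\sum\frac{v_iv_i^T}{L_i},\qquad L_i=(\zeta_i-t\langle v_i,e\rangle)^2+\langle v_i,\Gamma v_i\rangle.\tag{4}$$
It holds at $(t,\Gamma)=(0,I)$. At that point, the $\Gamma$-derivative of the right side minus the left side is $\mathrm{Id}-\mathcal T$. The implicit function theorem gives a smooth positive definite solution
$$\Gamma(t)=I+t\Gamma_1+t^2\Gamma_2+O(t^3).$$

For small $|t|$, the pair $(x+tFe,\ F\Gamma(t)F^T)$ is admissible. Indeed, if $s_i=0$ then $F^Tp_i=0$, so $y_i$ and $s_i$ do not change. The other $y_i$ remain positive. Condition (3) becomes $\sum v_iv_i^T/L_i\preceq\Gamma^{-1}$, which follows from (4) because $R\succeq0$.

*Step 4: expansion.* Put $Z=ee^T+\Gamma_2$. Then $L_i=1+t\eta_i+t^2\langle v_i,Zv_i\rangle+O(t^3)$, where
$$\eta_i=\langle v_i,\Gamma_1v_i\rangle-2\zeta_i\langle v_i,e\rangle.\tag{5}$$
Comparing the coefficients of $t$ and $t^2$ in (4) gives
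$$\Gamma_1=\sum\eta_iv_iv_i^T,\qquad \Gamma_1^2-\Gamma_2=\sum\eta_i^2v_iv_i^T-\mathcal T(Z).$$
Therefore
$$Z-\mathcal T(Z)=ee^T-S,\qquad\text{where }S=\sum\eta_i^2v_iv_i^T-\Gamma_1^2.\tag{6}$$

*Step 5: $S\succeq0$ and $\operatorname{tr}S\le1$.* Since $\sum v_iv_i^T\preceq I$, we have $|\sum c_iv_i|^2\le\sum c_i^2$ for all real $c_i$. Taking $c_i=\eta_i\langle v_i,w\rangle$ gives $|\Gamma_1w|^2\le\sum\eta_i^2\langle v_i,w\rangle^2$. Hence $S\succeq0$.

By (5),
$$\operatorname{tr}\Gamma_1^2=\sum\eta_i\langle v_i,\Gamma_1v_i\rangle=\sum\eta_i\big(\eta_i+2\zeta_i\langle v_i,e\rangle\big).$$
Using $|v_i|^2=1-\zeta_i^2$, we obtain
$$\begin{aligned}\operatorname{tr}S&=-\sum\big(\zeta_i^2\eta_i^2+2\zeta_i\eta_i\langle v_i,e\rangle\big)\\&=\sum\langle v_i,e\rangle^2-\sum\big(\zeta_i\eta_i+\langle v_i,e\rangle\big)^2\ \le\ 1.\end{aligned}$$

*Step 6: conclusion.* The coefficient of $t^2$ in $J$ along the curve is $\operatorname{tr}(F^TKF\,Z)+\varepsilon|Fe|^2$. By the self-adjointness of $\mathcal T$, equation (6) and Step 5,
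$$\operatorname{tr}(F^TKF\,Z)=\operatorname{tr}\big(H(Z-\mathcal T(Z))\big)=\nu-\operatorname{tr}(HS)\ge\nu(1-\operatorname{tr}S)\ge0.$$
Since $Fe\neq0$, the coefficient is strictly positive. The curve is admissible for both signs of $t$, so this contradicts maximality. ∎

**Proof of Theorem 5.** Let $A(C)$ denote the right side of (2). It is positive definite and order-reversing in $C$. For $C\succ0$, the pair $(0,C)$ is admissible exactly when $A(C)\preceq C^{-1}$. This holds for small positive multiples of $I$.

By Lemma 6, there is an admissible pair $(0,C)$ maximizing $\det C$, and then $C\succ0$. Put $C'=A(C)^{-1}\succeq C$. We have $A(C')\preceq A(C)=C'^{-1}$, so $(0,C')$ is admissible. Maximality forces $C'=C$, which is (2).

The convex hull of $\{(x,xx^T):x\in P\}$ is compact. If it did not contain $(0,C)$, separation would give a quadratic $q$ as in Proposition 7 with $\operatorname{tr}(KC)>\max_Pq$. This contradicts the proposition. So $(0,C)$ is a finite convex combination of points $(x,xx^T)$ with $x\in P$, and this combination defines $X$. ∎

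## 3. Proof of Theorems 1 and 2

Discard the zero $p_i$. The hypothesis $B^d\subset\operatorname{conv}\{p_i\}$ is equivalent to $P\subset B^d$. Take $C$ and $X$ from Theorem 5. Then
$$\operatorname{tr}C=\mathbb E|X|^2\le1.$$
Put $\theta=1/(m+1)\in(0,1)$ and $s_i=\langle p_i,Cp_i\rangle$.

### The inequality

We use three elementary facts.

- By convexity, $\operatorname{tr}C^{-\theta}\ge d\,(\operatorname{tr}C/d)^{-\theta}\ge d^{1+\theta}$, with equality throughout only for $C=I/d$.
- By Hölder's inequality in an eigenbasis of $C$, we have $\langle p_i,C^{1-\theta}p_i\rangle\le|p_i|^{2\theta}s_i^{1-\theta}$.
- The function $s^{1-\theta}/(1+s)$ has its unique maximum on $(0,\infty)$ at $s=m$.

Multiply (2) by $C^{1-\theta}$ and take traces:
$$d^{1+\theta}\le\operatorname{tr}C^{-\theta}=\sum_i\frac{\langle p_i,C^{1-\theta}p_i\rangle}{1+s_i}\le\frac{m^{1-\theta}}{m+1}\sum_i|p_i|^{2\theta}.$$
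This is (1).

### The equality case

Suppose equality holds. Then $C=I/d$ and every $s_i=m$. Thus
$$|p_i|^2=md,\qquad\sum_ip_ip_i^T=(m+1)d\,I.\tag{7}$$
Taking traces gives $mN=(m+1)d$. With $k=N-d$, this says $d=km$ and $N=k(m+1)$. Also $|X|=1$ almost surely. As $P\subset B^d$, every value of $X$ is a vertex of $P$.

Let $g=\sum p_i$. For $x\in P$, equation (7) gives
$$\sum_i y_i=N-\langle g,x\rangle,\qquad \sum_i y_i^2=N-2\langle g,x\rangle+mN|x|^2\le\frac{N^2}k-2\langle g,x\rangle.$$
At a vertex, at most $k$ of the $y_i$ are nonzero. By Cauchy–Schwarz,
$$(N-\langle g,x\rangle)^2\le k\sum_iy_i^2\le N^2-2k\langle g,x\rangle.\tag{8}$$
Putting $x=X$ and taking expectations gives $N^2+|g|^2/d\le N^2$, so $g=0$. Hence (8) is an equality at every vertex. So at every vertex exactly $k$ of the $y_i$ are nonzero, and each of these equals $m+1$.

Fix a vertex $x_0$, and let $\Sigma$ be the support of $y(x_0)$. Exactly $d$ constraints are tight at $x_0$, and their normals are independent. For each $j\notin\Sigma$, follow the edge on which $y_j$ increases while the other $d-1$ constraints stay tight. It ends at a vertex $x_j$. The support of $y(x_j)$ has size $k$, contains $j$, and lies in $\Sigma\cup\{j\}$. So it omits exactly one index $i(j)\in\Sigma$. In terms of the standard basis $(f_i)$ of $\mathbb R^N$,
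$$y(x_j)-y(x_0)=(m+1)(f_j-f_{i(j)}).$$
These $d$ independent vectors span the $d$-dimensional space $V=\{(\langle p_i,x\rangle)_i:x\in\mathbb R^d\}$. Therefore $V$ consists of the vectors with zero sum on each of the $k$ blocks $\{i\}\cup\{j:i(j)=i\}$, $i\in\Sigma$.

By (7), the Gram matrix of the $p_i$ is $(m+1)d$ times the orthogonal projection onto $V$. For a block of size $n$, the diagonal entries give $md=(m+1)d(1-1/n)$, so $n=m+1$. Thus $m$ is an integer, and it divides $d=km$. Distinct points in one block have inner product $-d$, and points in different blocks are orthogonal. This is the stated configuration.

Conversely, in that configuration each of the $k=d/m$ simplices has inradius $\sqrt{md}/m=\sqrt k$. The orthogonal components $x^{(1)},\dots,x^{(k)}$ of a vector $x\in B^d$ satisfy $\sum_j|x^{(j)}|\le\sqrt k$. So the convex hull contains $B^d$, and substitution shows equality in (1).

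This proves Theorem 2. Taking $m=1$ gives Theorem 1. ∎

### Proof of Corollary 3

(1) Let $k=N-d\ge1$ and $m=d/k$. Then (1) reads
$$\frac1N\sum_i|p_i|^{2\theta}\ge\Big(\frac{d^2}k\Big)^{\theta},\qquad\theta=\frac kN<1.$$
The power mean inequality gives the claim.

(2) Caps with centres $u_i$ and radius $\varphi$ cover the sphere exactly when $B^d\subset\operatorname{conv}\{u_i/\cos\varphi\}$. Apply the last display and the equality case of Theorem 2.

(3) The unit ball of $\ell_r^d$ contains $d^{1/2-1/r}B^d$, and $\|p\|_r\ge|p|$. Theorem 1 gives the lower bound $2d^{2-1/r}$. The points $\pm d^{1-1/r}e_j$ attain it. ∎

## 4. Proof of Theorem 4

Write $\operatorname{av}$ for the average over $1\le i\le2d$, and put $\beta=2\alpha/\sqrt d$. We must find a unit vector $z$ with
$$\operatorname{av}e^{2\alpha\langle u_i,z\rangle}\le\cosh\beta.$$
For the cross-polytope, the left side is $\frac1d\sum_j\cosh(2\alpha z_j)$. Its minimum is $\cosh\beta$, because $s\mapsto\cosh\sqrt s$ is convex. This proves the equality claim.

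Let $P=\{x:\langle u_i,x\rangle\le1\text{ for all }i\}$. If $P$ is unbounded, some unit vector $z$ has all $\langle u_i,z\rangle\le0$, and we are done. So assume $P$ is bounded. For $x\in P$, put
$$t_i=\langle u_i,x\rangle\le1,\qquad\rho=|x|^2/d.$$
When $x\ne0$, put $b=\beta/\sqrt\rho$. Taking $z=x/|x|$, it suffices to find a nonzero $x\in P$ with
$$\operatorname{av}e^{bt_i}\le\cosh\beta.\tag{9}$$

**Lemma 8.** *For all $\lambda\ge1$ and $\gamma\in\mathbb R$, some $x\in P$ satisfies*
$$\operatorname{av}(t_i^2+\gamma t_i)\le1+\lambda(\rho-1).$$

*Proof.* Apply Theorem 5 with $p_i=u_i$, and let $\bar s=\operatorname{av}s_i$. Multiplying (2) by $C$ and taking traces gives $\sum s_i/(1+s_i)=d$. By concavity, $\bar s\ge1$. Multiplying by $C^2$ instead gives
$$\operatorname{tr}C=\sum\frac{|Cu_i|^2}{1+s_i}\ge\sum\frac{s_i^2}{1+s_i}=\sum s_i-d=d(2\bar s-1)\ge d\bar s.$$
So for $x=X$ we have $\mathbb E\rho\ge\bar s\ge1$ and $\mathbb E\operatorname{av}(t_i^2+\gamma t_i)=\bar s$. The inequality holds in expectation, hence at some value of $X$. ∎

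In both cases we bound the exponential by a quadratic Hermite interpolant, a standard device in polarization problems (see [BDHSS]). The remaining work is to control the rescaling from $x$ to $z$.

### Case (a): $\sum u_i=0$

For $a,b>0$, let
$$\Phi(a,b)=\frac{ae^b+be^{-a}}{a+b}.$$
This is the height at $0$ of the chord of the exponential over $[-a,b]$. As $a$ runs over $(0,\infty)$, it increases strictly from $1$ to $e^b$. Put $c=\cosh\beta$. For $b>\log c$, define $a_*=a_*(b)$ by $\Phi(a_*,b)=c$. Then $a_*(\beta)=\beta$.

*Claim: $a_*b$ is a convex function of $b^2$ with negative derivative.*

Let $\sigma$ be the slope of the chord, and let $L=a_*+b$. Differentiating $e^b=c+\sigma b$ and $e^{-a_*}=c-\sigma a_*$ in $b$ gives
$$a_*'=-\frac{a_*}b\cdot\frac{e^b-\sigma}{\sigma-e^{-a_*}}=-\frac{a_*}b\big(1+\chi(L)\big),$$
where
$$\chi(L)=\frac{(L-2)e^L+L+2}{e^L-1-L}=\frac{\sum_{n\ge2}(n-2)L^n/n!}{\sum_{n\ge2}L^n/n!}>0.$$
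Recall that a quotient of power series, with positive denominator coefficients and monotone coefficient ratios, is monotone in the same direction on $(0,\infty)$. Thus $\chi$ is increasing. Also
$$\frac{\chi(L)}{L^2}=\frac{L/6}{\sum_{n\ge2}L^n/n!}+\frac{\sum_{n\ge2}\frac{n}{(n+1)(n+2)}L^n/n!}{\sum_{n\ge2}L^n/n!}$$
is a sum of two decreasing functions. Hence $0\le\chi'/\chi\le2/L$.

Now $W:=-d(a_*b)/d(b^2)=a_*\chi(L)/(2b)$ is positive, and
$$b\,\frac{d}{db}\log W=-2-\chi+b(1+a_*')\frac{\chi'}{\chi}\le-2-\chi+\frac{2b}L<0.$$
This proves the claim. With $\kappa=W(\beta)>0$, the tangent line at $b=\beta$ gives
$$a_*b\ge(1+\kappa)\beta^2-\kappa b^2.\tag{10}$$

Take $x$ from Lemma 8 with $\lambda=1+\kappa$ and $\gamma=0$. Since $\lambda>1$, we have $x\ne0$. Put $a=b\operatorname{av}t_i^2>0$. As $b^2\rho=\beta^2$, the lemma gives
$$ab\le(1+\kappa)\beta^2-\kappa b^2.\tag{11}$$

The numbers $bt_i\le b$ have mean $0$ and second moment $ab$. These are also the first two moments of the mean-zero probability distribution on $\{-a,b\}$. The quadratic interpolating $e^\tau$ doubly at $-a$ and simply at $b$ dominates $e^\tau$ for $\tau\le b$. Therefore
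$$\operatorname{av}e^{bt_i}\le\Phi(a,b).$$
If $b\le\log c$, then $\Phi(a,b)<e^b\le c$. Otherwise, (10) and (11) give $a\le a_*(b)$, so again $\Phi(a,b)\le c$. This proves (9).

### Case (b): $\beta\ge6$

Put $w_i=1+t_i\le2$, and define
$$\delta(b)=\frac b{e^{2b}-1},\qquad G_b(w)=\frac{e^{bw}-1}{e^{2b}-1},\qquad Q(w)=\delta(\beta)w+\omega w^2,$$
where $\omega=\frac14-\frac12\delta(\beta)$. For $b\ge5$ we have $(1+b)\delta(b)<0.002$ and $|\delta'(b)|\le b/(2\sinh^2b)<10^{-3}$.

Note that $Q(1+t)=\frac12+\frac t2+\omega(t^2-1)$. Lemma 8, with $\gamma=1/(2\omega)$ and $\lambda=\beta/(4\omega)$, gives $x\in P$ such that
$$\operatorname{av}Q(w_i)\le\tfrac12+\tfrac\beta4(\rho-1).\tag{12}$$
Since $Q\ge-\delta(\beta)^2/(4\omega)>-10^{-3}$, it follows that $\rho\ge1-2.01/\beta>0$. For $\beta\ge6$ we have $(1-2.01/\beta)(1+1.5/\beta)^2\ge1$. Hence $b\le\beta+1.5$.

If $b\le\beta-\log2$, then $e^{bt_i}\le e^\beta/2$ and (9) holds. So assume
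$$h:=\beta-b\in[-1.5,\ \log2].$$
In particular $b\ge5.3$. Substituting $\rho=\beta^2/b^2$ in (12) gives
$$\operatorname{av}Q(w_i)\le\frac12\Big(1+h+\frac{3b+h}{2b^2}\,h^2\Big)\le\frac12(1+h+0.3h^2).\tag{13}$$

Next we compare $G_b$ with $Q$. Write $G_b(w)=\delta(b)w+\psi(w)w^2$, where
$$\psi(w)=b\,\delta(b)\int_0^1(1-\tau)e^{\tau bw}\,d\tau.$$
The function $\psi$ is increasing and convex. We have $\psi(0)=b\delta(b)/2$, and $G_b(2)=1$ gives $\psi(2)=\frac14-\frac12\delta(b)$. So $\psi(2)-\psi(0)\ge\frac15$. Put $D=\delta(b)-\delta(\beta)$, so that $|D|\le10^{-3}|h|$. Then
$$G_b(w)-Q(w)=\tfrac12Dw(2-w)-w^2\big(\psi(2)-\psi(w)\big).$$

- For $0\le w\le2$, convexity of $\psi$ bounds this by $\frac{2-w}2\,(Dw-w^2/5)\le2D^2$.
- For $w<0$, monotonicity of $\psi$ bounds it by $Dw-w^2/8\le2D^2$.

The function $(e^h-1-h)/h^2$ is increasing and exceeds $0.32$ at $h=-1.5$. Together with (13), this gives
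$$\operatorname{av}G_b(w_i)\le\tfrac12(1+h+0.3h^2)+2\cdot10^{-6}h^2\le\tfrac12e^h.$$
Finally, $e^{bt}=e^{-b}+2\sinh b\cdot G_b(1+t)$. Hence
$$\operatorname{av}e^{bt_i}\le e^{-b}+e^h\sinh b=\cosh\beta-e^{-b}(\cosh h-1)\le\cosh\beta.$$
This proves (9) and completes the proof of Theorem 4. ∎
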